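\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\defn}[1]{{\bfseries #1}}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\KL}{\mathsf{D}}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Small}{\textsc{Small}}

\title{Perfect 1-factorisations in sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Wormald's conjecture that, for fixed $d\ge3$, a random $d$-regular graph of even order has a perfect $1$-factorisation with high probability. We deduce that the random graph process contains $d$ perfect matchings, every two of which form a Hamilton cycle, as soon as its minimum degree is $d$.
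\end{abstract}

\section{Introduction}

A \defn{$1$-factorisation} of a $d$-regular graph is a partition of its edges into $d$ perfect matchings. It is \defn{perfect} if the union of every two of these matchings is a Hamilton cycle. Kotzig~\cite{Kot} conjectured that every complete graph of even order has a perfect $1$-factorisation. We study the same structure in sparse random graphs. Throughout, the number of vertices $n$ is even.

Let $G_{n,d}$ be a uniformly random $d$-regular graph on $n$ vertices, where $d\ge3$ is fixed. Robinson and Wormald~\cite{RW92,RW94} showed that with high probability\footnote{That is, with probability $1-o(1)$ as $n\to\infty$.} (\whp) it is Hamiltonian and has a $1$-factorisation. Kim and Wormald~\cite{KW} showed that for even $d$ it \whp{} decomposes into Hamilton cycles. Wormald~\cite{Wor} conjectured a common strengthening of these results, which was recently restated as an open problem by Glock and Sgueglia~\cite{GS}. We prove it.

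\begin{theorem}\label{thm:reg}
For every fixed $d\ge3$, \whp{} $G_{n,d}$ has a perfect $1$-factorisation.
\end{theorem}

The \defn{random graph process} $(G_m)_{m\ge0}$ adds the edges of $K_n$ one at a time in a uniformly random order. Let $\tau_d$ be the first time at which the minimum degree is $d$. Glock and Sgueglia~\cite{GS} proved that if $p\ge C(d)\log n/n$, then \whp{} the binomial random graph $G(n,p)$ contains $d$ perfect matchings that pairwise form Hamilton cycles. They asked whether such matchings are already present at time $\tau_d$ \cite[Problem~8.1]{GS}. The answer is positive.

\begin{theorem}\label{thm:hit}
For every fixed $d\ge2$, \whp{} $G_{\tau_d}$ contains $d$ edge-disjoint perfect matchings, every two of which form a Hamilton cycle.
\end{theorem}

In particular, these matchings appear \whp{} in $G(n,p)$ if $np-\log n-(d-1)\log\log n\to\infty$. This is best possible, because of the minimum degree.

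\subsection{Discussion}

\paragraph{Hitting times}
The case $d=2$ of Theorem~\ref{thm:hit} is the hitting time theorem for Hamiltonicity, due to Bollob\'as~\cite{Bol84} and to Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}. Bollob\'as and Frieze~\cite{BF} found $\lfloor d/2\rfloor$ edge-disjoint Hamilton cycles in $G_{\tau_d}$; these are obtained from Theorem~\ref{thm:hit} by pairing up the matchings. For $d\ge3$, Theorem~\ref{thm:hit} is immediate from Theorem~\ref{thm:reg} and the following transference result.

\begin{theorem}\label{thm:transfer}
Fix $d\ge3$, and let $\mathcal P$ be a graph property, invariant under isomorphism, which $G_{n,d}$ has \whp. Then \whp{} $G_{\tau_d}$ has a spanning $d$-regular subgraph with property $\mathcal P$.
\end{theorem}

\paragraph{Extending a given family of matchings}
A random perfect matching forms a Hamilton cycle with a given one with probability $(1+o(1))\sqrt{\pi/(2n)}$. The main difficulty in this paper is to show that several such rare events are asymptotically independent. Kim and Wormald~\cite{KW} did this for certain patterns of pairs among independent random matchings. For $k$ given edge-disjoint matchings, Glock and Sgueglia~\cite{GS} showed that the joint probability is $\Theta(n^{-k/2})$, and they conjectured its asymptotic value. We confirm this conjecture in Section~\ref{sec:count}.

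\begin{proposition}\label{prop:count}
Fix $k\ge1$, and let $N_1,\dots,N_k$ be pairwise edge-disjoint perfect matchings of $K_n$. A uniformly random perfect matching forms a Hamilton cycle with each of them with probability $(1+o(1))(\pi/(2n))^{k/2}$.
\end{proposition}

Our arguments require $d$ and $k$ to be fixed. They say nothing about Kotzig's conjecture itself.

\subsection{Proof outline}

For the random graph process we adopt the plan used by Alon, Krivelevich and Michaeli~\cite{AKM} to embed a spanning structure at the connectivity threshold. The vertices of small degree are far apart, so they can be dealt with first, together with their neighbours, and the structure can then be completed on the remaining vertices. Here each vertex of small degree becomes the centre of a star with one edge from each matching. The new point is that the completed matchings retain almost no trace of where the stars were. This reduces the problem to random regular graphs.

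For Theorem~\ref{thm:reg} we use small subgraph conditioning. We then need the asymptotic probability that many overlapping random $2$-factors are all Hamilton cycles, and we impose these conditions one at a time. Exchanging two edges of a Hamilton cycle, as in a P\'osa rotation~\cite{Pos}, gives another Hamilton cycle if the two edges are suitably oriented. We allow only exchanges that are of this form for all the cycles obtained so far. An entropy argument shows that the orientations of these cycles look independent, so the allowed exchanges split and merge the cycles of the next $2$-factor at predictable rates. This determines the probability that it is a single cycle. The entropy argument uses the random ordering of Radhakrishnan~\cite{Rad}, and the use of splits and merges to identify the law of long cycles is in the spirit of~\cite{Sch,BKLM}.

\paragraph{Organisation of the paper}
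Section~\ref{sec:prelim} collects the results we quote. Section~\ref{sec:pairings} introduces a general pairing model and contains the entropy argument. In Section~\ref{sec:close} we compute the probability of simultaneous Hamiltonicity in this model. Theorem~\ref{thm:reg}, Theorem~\ref{thm:transfer} and Proposition~\ref{prop:count} are proved in Sections~\ref{sec:reg}, \ref{sec:hit} and~\ref{sec:count}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

If $N$ is a matching, then $N(x)$ is the partner of $x$. A set of even size $m$ has $(m-1)!!$ perfect matchings, where $(-1)!!=1$. We write $(x)_j$ for the falling factorial, and $x=y\pm z$ for $|x-y|\le z$. Logarithms are natural. In a multigraph, loops and double edges are cycles of lengths $1$ and $2$.

\subsection{Entropy}

We write $\Ent$ for entropy, $\MI$ for mutual information and $\KL(\cdot\|\cdot)$ for relative entropy. We use the chain rule, the concavity of conditional entropy in the joint law, and Pinsker's inequality $\KL(\nu\|\pi)\ge\frac12\|\nu-\pi\|_1^2$; see~\cite{CT}. We also need the following sharp form of an inequality of Carlen, Lieb and Loss~\cite{CLL}. Here $\mathsf u$ denotes the uniform distribution on the relevant set.

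\begin{theorem}[Bristiel and Caputo~\cite{BC}]\label{thm:BC}
Let $d\ge2$, let $\sigma$ be a random permutation of $[d]$ with law $\nu$, and let $\nu_i$ be the law of $\sigma(i)$. Then
\[
\sum_{i=1}^d\KL(\nu_i\|\mathsf u)\le\frac{d\log d}{\log d!}\,\KL(\nu\|\mathsf u).
\]
\end{theorem}

All we use is that the constant is smaller than $2$ when $d\ge3$.

\subsection{Random regular graphs}

In the \defn{configuration model}, each of $n$ vertices has $d$ points, and a uniformly random perfect matching of the $dn$ points defines a multigraph. Conditioned on being simple, this multigraph is $G_{n,d}$. Its numbers $X_\ell$ of cycles of length $\ell$ converge jointly to independent Poisson variables with means $(d-1)^\ell/(2\ell)$; see~\cite{Wor}. The next theorem is the small subgraph conditioning method of Robinson and Wormald.

\begin{theorem}[\cite{Jan,MRRW}; see {\cite[Theorem~4.1]{Wor}}]\label{thm:ssc}
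Let $\lambda_\ell>0$ and $\delta_\ell\ge-1$ be constants with $\sum_\ell\lambda_\ell\delta_\ell^2<\infty$. Let $Y,X_1,X_2,\dots$ be non-negative integer-valued random variables, depending on $n$, with $\E Y>0$. Suppose that
\begin{description}
\item[(a)] for every $s$, the variables $X_1,\dots,X_s$ converge jointly to independent Poisson variables with means $\lambda_1,\dots,\lambda_s$;
\item[(b)] $\E[Y(X_1)_{j_1}\cdots(X_s)_{j_s}]/\E Y\to\prod_{\ell\le s}(\lambda_\ell(1+\delta_\ell))^{j_\ell}$ for all fixed $j_1,\dots,j_s\ge0$;
\item[(c)] $\E Y^2/(\E Y)^2\le\exp(\sum_\ell\lambda_\ell\delta_\ell^2)+o(1)$.
\end{description}
Then, conditioned on $X_\ell=0$ for all $\ell$ with $\delta_\ell=-1$, \whp{} $Y>0$.
\end{theorem}

Let $U_{n,d}$ be the multigraph union of $d$ independent uniformly random perfect matchings of $K_n$. It is simple with probability $e^{-d(d-1)/4}+o(1)$.

\begin{theorem}[\cite{Jan,MRRW}]\label{thm:contig}
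Fix $d\ge3$. A property holds \whp{} for $G_{n,d}$ if and only if it holds \whp{} for $U_{n,d}$ conditioned on being simple.
\end{theorem}

In a \defn{random $2$-out graph}, every vertex is joined to a uniformly random pair of other vertices, independently.

\begin{theorem}[Frieze~\cite{Fri}]\label{thm:2out}
A random $2$-out graph of even order has a perfect matching \whp.
\end{theorem}

\section{Properties of random pairings}\label{sec:pairings}

The following model covers all the situations we shall meet. An \defn{$(n,K,\alpha)$-system} consists of at most $K$ types and at most $K$ tracks. A \defn{type} $t$ is given by a set $P_t$ of points. These sets are disjoint, and their sizes are even and lie between $\alpha n$ and $n$. A \defn{track} $j$ is given by a non-empty set $T_j$ of types and a perfect matching $N_j$ of $P^j=\bigcup_{t\in T_j}P_t$. The pairs of $N_j$ are called \defn{links}, and $n_j=|N_j|$. We require the following.
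\begin{description}
\item[(S1)] If $i\ne j$ and $t\in T_i\cap T_j$, then $N_i(x)\ne N_j(x)$ for at least $\alpha n$ points $x\in P_t$.
\item[(S2)] For every $j$, the graph on $T_j$ which joins $t$ and $t'$ when at least $\alpha n$ links of $N_j$ go between $P_t$ and $P_{t'}$ is connected.
\end{description}
A \defn{pairing} is a union of perfect matchings, one on each $P_t$. Let $M$ be a uniformly random pairing. On $P^j$, the matchings $M$ and $N_j$ together form disjoint alternating cycles, which we call the \defn{cycles of track $j$}. The \defn{length} of a cycle is its number of links. A track is \defn{Hamiltonian} if it has exactly one cycle.

In this section and the next, $n$ is large, and implicit constants depend only on $K$ and $\alpha$ unless we say otherwise.

A \defn{signing} is a family $f$ of maps $f_j:P^j\to\{-1,0,1\}$, one for each track, such that $f_j(N_j(x))=-f_j(x)$ for all $x\in P^j$. Put $J_t=\{j:t\in T_j\}$, and give each $x\in P_t$ the label $f(x)=(f_j(x))_{j\in J_t}$. A point $x$ is a \defn{defect} if $f(M(x))\ne-f(x)$. Let $\nu_t$ be the empirical distribution of the labels on $P_t$. Let $\pi_j$ be the empirical distribution of $f_j$ on $P^j$, which is symmetric under negation.

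\begin{lemma}\label{lem:balanced}
There is $C=C(K,\alpha)$ such that the following holds with probability at least $1-\exp(-n^{3/4})$. For every $\beta\ge n^{-1/3}$, every signing with at most $\beta n$ defects, and every type $t$,
\[
\Big\|\nu_t-\bigotimes_{j\in J_t}\pi_j\Big\|_1\le C\beta^{1/3}.
\]
\end{lemma}

A pairing with this property is called \defn{balanced}.

\begin{proof}
By adjusting $C$, it is enough to consider the $O(\log n)$ values of $\beta\ge n^{-1/3}$ that are powers of $1/2$ and lie below a small constant. Fix one of them.

Each $x\in P_t$ partitions $J_t$ into \emph{blocks}, according to the value of $N_j(x)$. Put two points in the same \emph{group} if they have the same type, have the same blocks, and for each $j$ have $N_j$-partners of the same type. There are $O(1)$ groups. Let $t(g)$ be the type of a group $g$, and let $\nu_g$ be the empirical distribution of the labels on $g$. The family $(\nu_g)_g$ is the \emph{profile} of the signing. There are $n^{O(1)}$ profiles.

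We first count the signings with a given profile. Order all points uniformly at random, and let $S(x)$ be the set of tracks $j$ for which $N_j(x)$ precedes $x$. The law of $S(x)$ depends only on the group of $x$. It is invariant under complementation, as we see by reversing the order. It gives probability at least $1/(K+1)!$ to every union of blocks. For a group $g$, let $S$ have this law, let $X$ have law $\nu_g$, and put $I_g=\E_S\,\MI(X_S;X_{S^c})$.

Let $f$ be a uniformly random signing with the given profile. The coordinates of $f(x)$ in $S(x)$ are determined by the labels of earlier points. Moreover, the average over $x\in g$ of the law of $f(x)$ is $\nu_g$. The chain rule and concavity therefore give
\begin{equation}\label{eq:count}
\Ent(f)\le\sum_g|g|\,\E_S\Ent(X\mid X_S)=\frac12\sum_g|g|\big(\Ent(\nu_g)-I_g\big).
\end{equation}
For the equality we used $\Ent(X\mid X_S)+\Ent(X\mid X_{S^c})=\Ent(X)-\MI(X_S;X_{S^c})$. The left-hand side of \eqref{eq:count} is the logarithm of the number of signings.

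Next fix a signing, and consider the event that it has at most $\beta n$ defects. The set $D$ of defects is closed under $M$, and there are $\exp(O(n\beta\log(1/\beta)))$ choices for it. Fix $D$ and condition on its being closed. Suppose that $P_t\sm D$ has $m$ points, of which $m_a$ have label $a$. They can all be matched to points of opposite label only if $m_a=m_{-a}$ for all $a$. In that case this happens with probability
\[
\frac{(m_0-1)!!\prod_{\{a,-a\},\,a\ne0}m_a!}{(m-1)!!}
=n^{O(1)}\Big(\frac{\prod_am_a!}{m!}\Big)^{1/2}
=\exp\Big(-\tfrac12|P_t|\Ent(\nu_t)+O(n\beta\log(1/\beta))\Big).
\]
We multiply over the types and combine this with \eqref{eq:count}, using
\[
\sum_t|P_t|\Ent(\nu_t)-\sum_g|g|\Ent(\nu_g)=\sum_g|g|\,\KL(\nu_g\|\nu_{t(g)}).
\]
The expected number of signings with the given profile and at most $\beta n$ defects is then at most $\exp(-\Phi/2+O(n\beta\log(1/\beta)))$, where
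\[
\Phi=\sum_g|g|\big(\KL(\nu_g\|\nu_{t(g)})+I_g\big).
\]
Hence, with probability at least $1-\exp(-\Omega(n^{7/9}))$, every signing with at most $\beta n$ defects has $\Phi\le\beta^{2/3}n$.

It remains to show that such a signing satisfies the stated bound. Call two distributions \emph{close} if their $\ell_1$-distance is $O(\beta^{1/3})$. By Pinsker's inequality and the Cauchy--Schwarz inequality, the empirical distribution on any union of groups in $P_t$ of total size $\Omega(n)$ is close to $\nu_t$. If $g\subseteq P_t$ is a group of size $\Omega(n)$ and $S$ is a union of its blocks, then $\nu_g$ is close to the product of its marginals on $S$ and $S^c$. The same is then true of $\nu_t$. By (S1), every two tracks in $J_t$ are separated by such a set $S$. Applying these $O(1)$ factorisations in turn, we find that $\nu_t$ is close to the product of its one-dimensional marginals.

Since there are few defects, the marginal of $f_j$ on $P_t$ is within $O(\beta)$ of a symmetric distribution. Suppose that $t$ and $t'$ are adjacent in the graph from (S2). The points of $P_t$ whose $N_j$-partner is in $P_{t'}$ form a union of groups of size at least $\alpha n$, and so do their partners. The proportion of zeros of $f_j$ is the same on these two sets. Thus the marginals of $f_j$ on $P_t$ and $P_{t'}$ are close. By connectivity, all of them are close to $\pi_j$.
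\end{proof}

\section{Making all tracks Hamiltonian}\label{sec:close}

Call a pair of points \defn{legal} if both have the same type. A \defn{circuit} of track $j$ is a set $Q$ of disjoint legal pairs which, together with $|Q|$ links of $N_j$, forms a single alternating cycle. Put $w(Q)=\prod_{e\in Q}|P_{t(e)}|^{-1}$, where $t(e)$ is the type of $e$. Define
\[
\mu_L=\sum_Qw(Q),
\]
where the sum is over all sets $Q$ with $|Q|\le L$ that are circuits of at least one track. Each set is counted once. For fixed $L$ we have $\mu_L=O_L(1)$, and the circuits through a given point contribute $O_L(1/n)$.

Let $\Sigma$ be the sum of the points of a Poisson process on $(0,1]$ with intensity $dy/(2y)$. Its law has no atoms, since the largest point has a density given the others. As $\E\Sigma=1/2$, the constant $\kappa=1/\pr(\Sigma\le1)$ is finite. Let $\cH$ be the event that all tracks are Hamiltonian.

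\begin{theorem}\label{thm:tracks}
For all $K,\alpha$ and $\eta>0$ there is $L_0$ such that for every $L\ge L_0$ and all sufficiently large $n$, every $(n,K,\alpha)$-system satisfies
\[
\pr(\cH)=(1\pm\eta)\,e^{-\mu_L}\prod_j\kappa\sqrt{L/n_j}.
\]
\end{theorem}

\begin{corollary}\label{cor:plant}
Let $E$ be a set of boundedly many disjoint legal pairs. If $E$ contains a circuit, then $\pr(\cH\mid E\subseteq M)=0$. Otherwise $\pr(\cH\mid E\subseteq M)=(1+o(1))\pr(\cH)$, uniformly in $E$ and in the system.
\end{corollary}

\begin{proof}
The first statement is clear. For the second, delete the points of $E$. In each track, replace every maximal path that alternates between links and pairs of $E$ by one link joining its ends. We obtain an $(n,K,\alpha/2)$-system, and $\pr(\cH\mid E\subseteq M)$ is the probability that all its tracks are Hamiltonian. Only boundedly many points and links have changed, so for each fixed $L$ the value of $\mu_L$ changes by $o(1)$. Apply Theorem~\ref{thm:tracks} to both systems, with $\eta$ arbitrarily small.
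\end{proof}

The main step towards Theorem~\ref{thm:tracks} is the next lemma. Number the tracks $1,\dots,r$. Let $\cH'$ be the event that tracks $1,\dots,r-1$ are Hamiltonian. Let $\cE$ be the event that $\cH'$ holds and track $r$ has no cycle of length at most $L$.

\begin{lemma}\label{lem:switch}
For every $\eta>0$, if $L\ge L_0(K,\alpha,\eta)$ is fixed and $n$ is large enough, then
\[
\pr(\cH)=(1\pm\eta)\,\kappa\sqrt{L/n_r}\;\pr(\cE)\pm\exp(-n^{2/3}).
\]
\end{lemma}

\begin{proof}
Write $m=n_r$. We choose $\eps>0$ small in terms of $K,\alpha,\eta$, and then $L$ large in terms of these and $\eps$. Unless another track is named, cycles and links are those of track $r$. Choose a uniformly random link, the \emph{root}, independently of $M$.

\paragraph{Switchings}
Let $x,y$ be points of the same type with $y\notin\{x,M(x)\}$. The \emph{switching} $(x,y)$ replaces the pairs $\{x,M(x)\}$ and $\{y,M(y)\}$ by $\{x,y\}$ and $\{M(x),M(y)\}$, giving a pairing $M'$. The map $(M,x,y)\mapsto(M',x,M(x))$ is an involution.

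Suppose that $M\in\cH'$. For $j<r$ let $f_j:P^j\to\{-1,1\}$ alternate along the unique cycle of track $j$. If $x,y\in P^j$ and $f_j(x)=f_j(y)$, then the switching reverses a segment of this cycle. If $f_j(x)\ne f_j(y)$, then it splits the cycle in two. Define the \emph{kind} of a point $x\in P^r$ to be its type $t$ together with the values $f_j(x)$ for $j\in J_t\sm\{r\}$. Then $M'\in\cH'$ if and only if $x$ and $y$ have the same kind.

In track $r$, a switching with $x,y$ on different cycles merges these cycles. Its inverse is a switching $(x,x')$, where $x$ and $x'$ are the end points of an \emph{arc}, by which we mean a proper subpath of a cycle that starts and ends with a link.

For $t\in T_r$ put $\theta_t=2^{1-|J_t|}|P_t|/(2m)$, so that $\theta_t=\Theta(1)$. Orient the cycles, so that each link has a tail and a head. Let $M\in\cH'$ be balanced, let $1\le h\le m$, and let $A$ be the set of links of at most $m/h$ disjoint arcs or cycles. We claim that, for each kind of type $t$,
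\begin{equation}\label{eq:equi}
\text{the number of heads of links of $A$ of this kind is }\theta_t|A|+O(nh^{-1/9}),
\end{equation}
and that the same holds for tails. Indeed, let $f_r$ be $1$ on the heads of $A$, $-1$ on its tails, and $0$ elsewhere. The signing $(f_1,\dots,f_r)$ has at most $4m/h$ defects, and Lemma~\ref{lem:balanced} applies with $\beta=\max\{4m/(hn),n^{-1/3}\}$. For a union of whole cycles there are no defects, and the error is $O(n^{8/9})$.

\paragraph{The root cycle is long}
Let $Z$ be the number of points on cycles of length at most $2\eps m$. Suppose that $M\in\cE$ is balanced and $x$ is such a point. By \eqref{eq:equi}, there are $\Omega(n)$ points $y$ of the same kind outside the cycle of $x$. Each switching $(x,y)$ produces some $M'\in\cE$. The triple $(M,x,y)$ is determined by $M'$, $x$ and the length of the original cycle of $x$, so each $M'$ arises at most $4\eps m^2$ times. It follows that $\E[Z\mathbf 1_\cE]=O(\eps n)\pr(\cE)+O(ne^{-n^{3/4}})$. Therefore
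\begin{equation}\label{eq:shortroot}
\pr(\cE\text{ holds and the root cycle has length at most }2\eps m)=O(\eps)\pr(\cE)+O(e^{-n^{3/4}}).
\end{equation}

\paragraph{The other cycles}
Put $a_1=L+1$, $h_i=\lceil\sqrt{a_i}\rceil$ and $a_{i+1}=a_i+h_i$. The \emph{windows} are the $O(\sqrt n)$ intervals $[a_i,a_{i+1})$ with $a_i\le m$. Put $\rho_i=\frac12\log(a_{i+1}/a_i)$. For a vector $z=(z_i)$ of non-negative integers, let $\Omega(z)$ be the set of rooted pairings in $\cH'$ in which no non-root cycle has length at most $L$, and exactly $z_i$ non-root cycles have their length in the $i$th window, for each $i$. Put $p(z)=\pr(\Omega(z))$, so that $p(0)=\pr(\cH)$. Call $z$ \emph{light} if $\sum_iz_ia_{i+1}\le(1-\eps)m$.

Let $e_i$ be the $i$th unit vector. We claim that if $z+e_i$ is light, then
\begin{equation}\label{eq:ratio}
(z_i+1)\,p(z+e_i)=\rho_i\big(1+O(a_i^{-1/18}/\eps)\big)p(z)+O(n^2e^{-n^{3/4}}).
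\end{equation}
Write $a=a_i$ and $h=h_i$. In a member of $\Omega(z+e_i)$, consider the switchings $(x,y)$ in which $x$ lies on a non-root cycle of some length $\ell\in[a,a+h)$, the point $y$ lies on the root cycle, and $x,y$ have the same kind. Give such a switching the weight $1/(4\theta_t\ell\ell_0)$, where $t$ is the type of $x$ and $\ell_0\ge\eps m$ is the length of the root cycle. We count the total weight in two ways.

Suppose that the initial pairing is balanced. There are $2\ell$ choices of $x$ on a cycle of length $\ell$, and by \eqref{eq:equi} each has $2\theta_t\ell_0+O(n^{8/9})$ partners $y$. So the weight leaving this rooted pairing is $(z_i+1)(1+O(n^{-1/9}/\eps))$.

Now take a balanced member of $\Omega(z)$. Its root cycle has some length $\ell'\ge\eps m+a+h$. The switchings arriving at it correspond to the arcs of the root cycle that avoid the root, have $\ell\in[a,a+h)$ links, and have end points of the same kind. Each such arc gives two switchings, one for each order of its end points. Their weight is
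\[
\frac1{4\theta_t\ell(\ell'-\ell)}=\frac{1+O(a^{-1/2}/\eps)}{4\theta_t\,a(\ell'-a)}.
\]
Number the links of the root cycle $0,1,\dots,\ell'-1$ in order, with the root numbered $0$. For $1\le q\le\ell'-a-h$, the possible last links of an arc with first link $q$ form an interval of $h$ links. Let $\Delta_q$ be the maximum, over all kinds, of the absolute difference between the number of heads of that kind in this interval and the corresponding $\theta_th$.

The intervals with $q$ in a given residue class modulo $h$ are disjoint. For each kind, apply \eqref{eq:equi} to the union of those with a surplus of this kind, and to the union of those with a deficit. Summing over kinds and residue classes gives $\sum_q\Delta_q=O(nh^{8/9})$. For each such $q$, the number of arcs whose last head has the same kind as the tail of link $q$ is $\theta_th\pm\Delta_q$, where $t$ is the type of that tail. The remaining values of $q$ account for $O(h^2)$ arcs. So the arriving weight is
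\[
\frac h{2a}\big(1+O(h^{-1/9}/\eps)\big)=\rho_i\big(1+O(a^{-1/18}/\eps)\big).
\]
The weight leaving or arriving at any unbalanced rooted pairing is $O(n^2)$. This proves \eqref{eq:ratio}.

\paragraph{Summation}
Let $\rho_i^\pm=\rho_i(1\pm C'a_i^{-1/18}/\eps)$, where $C'$ is the implicit constant in \eqref{eq:ratio}. As $L$ is large, $0\le\rho_i^-\le\rho_i^+\le1$. Iterating \eqref{eq:ratio}, we see that for light $z$ the value $p(z)$ lies between the two quantities
\[
p(0)\prod_i\frac{(\rho_i^{\pm})^{z_i}}{z_i!},
\]
up to an additive error $O(n^3e^{-n^{3/4}})$. There are only $\exp(O(\sqrt n\log n))$ light vectors, and $\sum_i|\rho_i^\pm-\rho_i|=O(L^{-1/18}/\eps)$. Let $Z_i$ be independent Poisson variables with means $\rho_i$. Then
\[
\sum_{z\text{ light}}p(z)=p(0)\,e^{\sum_i\rho_i}\Big(\pr\big((Z_i)\text{ is light}\big)+O(L^{-1/18}/\eps)\Big)\pm e^{-n^{0.7}}.
\]
We have $e^{\sum_i\rho_i}=(1+O(1/L))\sqrt{m/L}$. We may realise $Z_i$ as the number of points in $[a_i/m,a_{i+1}/m)$ of a Poisson process with intensity $dy/(2y)$. Then $\E|\sum_iZ_ia_{i+1}/m-\Sigma|=O(L/m+m^{-1/2})$, so the probability that $(Z_i)$ is light tends to $\pr(\Sigma\le1-\eps)$. This tends to $1/\kappa$ as $\eps\to0$.

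If $z$ is light, then $\Omega(z)\subseteq\cE$. In every other rooted pairing in $\cE$, the non-root cycles have total length at least $(1-2L^{-1/2})(1-\eps)m$, so the root cycle has length at most $2\eps m$. By \eqref{eq:shortroot},
\[
\sum_{z\text{ light}}p(z)=(1-O(\eps))\pr(\cE)+O(e^{-n^{3/4}}).
\]
Comparing the two expressions for this sum proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tracks}]
We use induction on the number $r$ of tracks, for all $\alpha$ at once. The case $r=0$ is trivial. We may thus apply the theorem, and with it Corollary~\ref{cor:plant}, to the system formed by the first $r-1$ tracks. Fix a large $L$; implicit constants may now depend on $L$ and on the order of the moment below.

Let $\mathcal Q$ be the family of circuits of track $r$ of size at most $L$ that are not circuits of an earlier track. Put $\mu=\sum_{Q\in\mathcal Q}w(Q)$. This is the amount by which $\mu_L$ increases when track $r$ is added. Let $Z$ be the number of cycles of track $r$ of length at most $L$. By Corollary~\ref{cor:plant}, for fixed $s$,
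\[
\E[(Z)_s\mid\cH']=(1+o(1))\sum w(Q_1)\cdots w(Q_s).
\]
The sum is over tuples of point-disjoint members of $\mathcal Q$ whose union contains no circuit of an earlier track.

Consider a tuple in $\mathcal Q^s$ that is missing from this sum. Either two of its members share a link of $N_r$, or two distinct links of $N_r$ used by the tuple are joined by a link of an earlier track. Indeed, if neither happens, then a circuit of an earlier track inside the union uses only links of $N_r$, and so equals some $Q_i$. In both cases there are only $O(n^{\ell-1})$ such tuples with $\sum_i|Q_i|=\ell$, each of weight $O(n^{-\ell})$. Hence $\E[(Z)_s\mid\cH']=\mu^s+o(1)$.

As $\mu$ is bounded, the method of moments gives $\pr(\cE)=(1+o(1))e^{-\mu}\pr(\cH')$. By induction this is at least $n^{-O(1)}$, so the additive error in Lemma~\ref{lem:switch} is negligible. That lemma and the induction hypothesis, both applied with $\eta/4$, complete the proof.
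\end{proof}

\section{Perfect 1-factorisations of random regular graphs}\label{sec:reg}

In this section we prove Theorem~\ref{thm:reg}, working in the configuration model. A \defn{colouring} is a choice, at each vertex, of a bijection from its points to $[d]$. It is \defn{valid} if matched points have the same colour, and \defn{perfect} if in addition every two colours form a Hamilton cycle. Let $Y$ be the number of perfect colourings. Put
\[
\lambda_\ell=\frac{(d-1)^\ell}{2\ell},\qquad
\gamma_\ell=(-1)^\ell(d-1)^{1-\ell},\qquad
c_\ell=\frac{d(d-1)}{2\ell}\mathbf 1_{\ell\text{ even}},\qquad
\delta_\ell=\gamma_\ell-\frac{c_\ell}{\lambda_\ell}.
\]
A labelled cycle of length $\ell$ has $2\ell\lambda_\ell(1+\gamma_\ell)$ proper edge-colourings with colours from $[d]$, and $2\ell c_\ell$ of them use only two colours. So $2\ell\lambda_\ell(1+\delta_\ell)$ of them use at least three colours. In particular, $\delta_1=\delta_2=-1$, and $\delta_\ell>-1$ for $\ell\ge3$. Also $\sum_\ell\lambda_\ell\delta_\ell^2<\infty$.

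Since $X_1=X_2=0$ is the event that the multigraph is simple, Theorem~\ref{thm:reg} follows once we verify conditions \textbf{(b)} and \textbf{(c)} of Theorem~\ref{thm:ssc}.

\subsection{One colouring}

Fix a colouring. Define a system $\cS$ whose types are the $d$ colours. It has a track for each pair of colours, whose links join the two points of these colours at each vertex. Conditions (S1) and (S2) clearly hold. Given that the colouring is valid, the matching of the points is a uniformly random pairing of $\cS$, and the colouring is perfect precisely when $\cH$ holds. Write $p_\cS$ for the probability of $\cH$ in $\cS$. Then
\begin{equation}\label{eq:first}
\E Y=(d!)^n\,\frac{((n-1)!!)^d}{(dn-1)!!}\;p_\cS,\qquad
\mu_L(\cS)=\sum_{\ell\le L}c_\ell+o(1).
\end{equation}
By Theorem~\ref{thm:tracks}, $p_\cS=\Theta(n^{-d(d-1)/4})$, and in particular $\E Y>0$.

The ratio in \textbf{(b)} equals $\E[\prod_\ell(X_\ell)_{j_\ell}\mid\cH]$, computed in $\cS$. By Corollary~\ref{cor:plant}, a bounded properly coloured subgraph with $e$ edges is present with conditional probability $(1+o(1))n^{-e}$ if it has no two-coloured cycle, and with probability $0$ otherwise. The union of a tuple of distinct cycles that are not vertex-disjoint has more edges than vertices, so such tuples contribute $O(1/n)$. The vertex-disjoint tuples contribute $\prod_\ell(\lambda_\ell(1+\delta_\ell))^{j_\ell}+o(1)$. This proves \textbf{(b)}.

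\subsection{Two colourings}

Given one colouring, a second is described by $\sigma=(\sigma_v)\in(S_d)^n$: the point at $v$ with first colour $i$ has second colour $\sigma_v(i)$. Put $n_{ij}=|\{v:\sigma_v(i)=j\}|$. Both colourings can be valid only if all $n_{ij}$ are even. In that case let $p_\sigma$ be the probability that both are perfect, given that both are valid, and put
\[
W(\sigma)=\frac{(dn-1)!!\prod_{i,j}(n_{ij}-1)!!}{((n-1)!!)^{2d}}.
\]
Otherwise put $W(\sigma)=p_\sigma=0$. With $\sigma$ uniformly random, \eqref{eq:first} gives
\begin{equation}\label{eq:second}
\frac{\E Y^2}{(\E Y)^2}=\E_\sigma\Big[W(\sigma)\,\frac{p_\sigma}{p_\cS^2}\Big].
\end{equation}
Call $\sigma$ \defn{typical} if each element of $S_d$ occurs $n/d!\pm n^{2/3}$ times in it.

\begin{lemma}\label{lem:W}
We have $\E_\sigma W\to\exp(\sum_\ell\lambda_\ell\gamma_\ell^2)$. The atypical $\sigma$ contribute $\exp(-\Omega(n^{1/3}))$ to this expectation.
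\end{lemma}

\begin{proof}
Write $s=(d-1)^2$, and let $\nu$ be the empirical distribution of the $\sigma_v$. For even $m$ we have $(m-1)!!=\Theta((m/e)^{m/2})$, and the ratio tends to $\sqrt2$ as $m\to\infty$. So, when all $n_{ij}$ are even,
\begin{equation}\label{eq:W}
W=\Theta(1)\cdot\exp\Big(\frac12\sum_{i,j}n_{ij}\log\frac{dn_{ij}}n\Big),
\end{equation}
and for typical $\sigma$ the first factor is $2^{s/2}+o(1)$. By Theorem~\ref{thm:BC}, $W=O(\exp(\vartheta n\KL(\nu\|\mathsf u)))$ for some $\vartheta=\vartheta(d)<1$.

A given value of $\nu$ has probability at most $\exp(-n\KL(\nu\|\mathsf u))$. If it is typical, this bound can be multiplied by $O(n^{-(d!-1)/2})$, by Stirling's formula. Pinsker's inequality now gives the statement about atypical $\sigma$. It also shows that the contribution of $\|\nu-\mathsf u\|_1>A/\sqrt n$ tends to $0$ when $n\to\infty$ and then $A\to\infty$.

In the remaining range, the exponent in \eqref{eq:W} is $\frac d4\|\Xi\|_2^2+o(1)$, where $\Xi$ is the matrix with entries $(n_{ij}-n/d)/\sqrt n$. The covariance of a uniformly random permutation matrix is $1/(d-1)$ times the projection onto the $s$-dimensional space of matrices with zero row and column sums. By the central limit theorem, $\|\Xi\|_2^2$ converges in law to $\chi^2_s/(d-1)$.

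As $n$ is even, all $n_{ij}$ are even if and only if this holds for the $s$ entries with $i,j<d$. For each such $(i,j)$, there are two permutation matrices whose upper left $(d-1)\times(d-1)$ corners differ only in that entry. Hence no non-empty sum of these $s$ entries has constant parity over $S_d$. By characteristic functions, the $s$ parities are asymptotically uniform and independent of $\Xi$. Therefore
\[
\E_\sigma W\to2^{s/2}\cdot2^{-s}\cdot\Big(1-\frac d{2(d-1)}\Big)^{-s/2}=\Big(\frac{d-1}{d-2}\Big)^{s/2}.
\]
Finally, $\sum_\ell\lambda_\ell\gamma_\ell^2=\frac s2\sum_\ell(d-1)^{-\ell}/\ell=\frac s2\log\frac{d-1}{d-2}$.
\end{proof}

\begin{lemma}\label{lem:psigma}
Uniformly over typical $\sigma$ with all $n_{ij}$ even,
\[
p_\sigma/p_\cS^2\to\exp\Big(\sum_\ell\big(c_\ell^2/\lambda_\ell-2c_\ell\gamma_\ell\big)\Big).
\]
\end{lemma}

\begin{proof}
Define a system $\cS_\sigma$ in which the type of a point is its pair of colours $(i,j)$. Its tracks are the $\binom d2$ tracks of the first colouring and the $\binom d2$ tracks of the second. Then $p_\sigma$ is the probability of $\cH$ in $\cS_\sigma$.

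We check that this is an $(n,d^2,1/(2\cdot d!))$-system. Two tracks of the same colouring have no common link. Tracks $\{i,i'\}$ of the first colouring and $\{j,j'\}$ of the second disagree at the points of type $(i,j)$ whose vertex has $\sigma_v(i')\ne j'$. Such permutations exist because $d\ge3$, which gives (S1). The graph in (S2) is $K_{d,d}$ minus a perfect matching, and this is connected for $d\ge3$.

A circuit of $\cS_\sigma$ is a cycle on $[n]$ with two proper edge-colourings, at least one of which uses only two colours. Fix such a pair of colourings of a labelled $\ell$-cycle. There are $(1+o(1))n/(d(d-1))$ choices for each vertex, and each edge has weight $(1+o(1))d/n$. Each circuit is obtained $2\ell$ times. By inclusion--exclusion, the circuits of size $\ell$ have total weight tending to
\[
\frac{(d-1)^{-\ell}}{2\ell}\Big(2\cdot2\ell c_\ell\cdot2\ell\lambda_\ell(1+\gamma_\ell)-(2\ell c_\ell)^2\Big)=2c_\ell(1+\gamma_\ell)-\frac{c_\ell^2}{\lambda_\ell}.
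\]
Every track of $\cS$ or $\cS_\sigma$ has $n$ links, and $\cS_\sigma$ has twice as many tracks as $\cS$. By Theorem~\ref{thm:tracks}, for $L$ large in terms of $\eta$,
\[
p_\sigma/p_\cS^2=(1+O(\eta))\exp\big(2\mu_L(\cS)-\mu_L(\cS_\sigma)\big).
\]
By \eqref{eq:first}, the exponent tends to the $L$th partial sum of the series in the statement. This series converges absolutely, and $\eta$ is arbitrary.
\end{proof}

Since $p_\sigma/p_\cS^2\le n^{O(1)}$ for every $\sigma$, the atypical $\sigma$ contribute $o(1)$ to \eqref{eq:second}. Lemmas~\ref{lem:W} and~\ref{lem:psigma} now give
\[
\frac{\E Y^2}{(\E Y)^2}\to\exp\Big(\sum_\ell\big(\lambda_\ell\gamma_\ell^2-2c_\ell\gamma_\ell+c_\ell^2/\lambda_\ell\big)\Big)=\exp\Big(\sum_\ell\lambda_\ell\delta_\ell^2\Big).
\]
This is \textbf{(c)}, and Theorem~\ref{thm:reg} is proved.\qed

\section{Constructing a regular subgraph at the hitting time}\label{sec:hit}

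In this section we prove Theorem~\ref{thm:transfer}. Lemma~\ref{lem:prep} sets aside the vertices of small degree, as in~\cite{AKM}. Lemma~\ref{lem:hide} shows that doing so has almost no effect on the distribution of the graph we build.

We use the standard device of giving the edges directions. Assign to each ordered pair $(u,v)$ of distinct vertices an independent uniform label in $[0,1]$. Let $\vec G(p)$ consist of the ordered pairs with label at most $p$, and let $G(p)\sim G(n,2p-p^2)$ be its underlying graph. Ordering the edges of $K_n$ by the smaller of their two labels gives the random graph process.

Put $p_0=0.45\log n/n$ and $p_1=\log n/n$. Then \whp{} $G(p_0)$ has an isolated vertex and $G(p_1)$ has minimum degree at least $d$, so that
\begin{equation}\label{eq:sandwich}
G(p_0)\subseteq G_{\tau_d}\subseteq G(p_1).
\end{equation}
Fix a positive integer $R$. Let $B$ be the set of vertices with out-degree less than $4dR+2$ in $\vec G(p_0)$, and put $V'=[n]\sm B$. Let $\Small\subseteq B$ be the set of vertices with degree at most $d$ in $G(p_0)$. An edge at $v\in B$ is \defn{available} for $v$ if it belongs to $G(p_0)$ or is one of the first $d$ edges at $v$ in the process. When \eqref{eq:sandwich} holds, all available edges belong to $G_{\tau_d}$.

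\begin{lemma}\label{lem:prep}
The following hold \whp:
\begin{description}
\item[(a)] $|B|\le n^{0.6}$;
\item[(b)] every vertex of $V'$ has at least $4dR$ out-neighbours in $V'$ in $\vec G(p_0)$;
\item[(c)] there are vertex-disjoint stars, one centred at each $v\in B$, each consisting of $d$ edges available for its centre.
\end{description}
\end{lemma}

\begin{proof}
Let $U$ be a vertex set of bounded size, and let $v\in U$. The probability that $v$ has fewer than $4dR+2$ out-neighbours outside $U$ in $\vec G(p_0)$ is $n^{-0.45+o(1)}$. The probability that it has at most $d$ neighbours outside $U$ in $G(p_0)$ is $n^{-0.9+o(1)}$. Such events are independent for different $v\in U$, and are independent of the labels inside $U$. In particular, \textbf{(a)} follows from Markov's inequality.

We claim that \whp{} $G(p_1)$ has the following properties:
\begin{description}
\item[(P1)] no vertex of $B$ lies on a cycle of length at most $4$;
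\item[(P2)] no vertex of $B$ has two other vertices of $B$ within distance $2$;
\item[(P3)] no vertex of $\Small$ has another vertex of $B$ within distance $2$.
\end{description}
The expected number of cycles violating (P1) is at most $n^{-0.45+o(1)}$. A violation of (P2) or (P3) gives a tree on at most five vertices which contains three vertices of $B$, or contains a vertex of $\Small$ and another vertex of $B$. The expected number of such trees is at most $n^{1-1.35+o(1)}$. This proves the claim.

By (P2), no vertex has three neighbours in $B$, which gives \textbf{(b)}. For \textbf{(c)}, assume \eqref{eq:sandwich}. Call a neighbour of $v\in B$ in $G(p_1)$ \emph{bad} if it lies in $B$ or is adjacent to a vertex of $B\sm\{v\}$. A vertex of $\Small$ has $d$ available edges and, by (P3), no bad neighbour. Any other vertex of $B$ has at least $d+1$ available edges and, by (P1) and (P2), at most one bad neighbour. For each $v\in B$ choose $d$ available edges that avoid its bad neighbours. These stars are disjoint.
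\end{proof}

Now take any $b\le n^{0.6}$ vertex-disjoint stars with $d$ edges each, and colour the edges of each star $1,\dots,d$. Let $V_i$ be the set of the $n-2b$ vertices not covered by an edge of colour $i$. Extend the edges of colour $i$ to a perfect matching $M_i$ of $K_n$ by adding a uniformly random perfect matching of $V_i$, independently for each $i$. Let $F$ be the multigraph union of $M_1,\dots,M_d$.

\begin{lemma}\label{lem:hide}
For every multigraph property that is invariant under isomorphism, the probabilities that $F$ and $U_{n,d}$ have it differ by $o(1)$, uniformly in the stars.
\end{lemma}

\begin{proof}
Relabel the vertices by a uniformly random permutation. Given a $d$-tuple of perfect matchings, call a sequence of vertices \emph{scattered} if, in their union, none of these vertices lies on a double edge and any two are at distance at least $3$. The tuple $(M_1,\dots,M_d)$, together with the sequence of centres of the stars, is now uniform among all tuples with a scattered sequence of length $b$. So the probability of a given tuple is proportional to $q_b$, where $q_i$ denotes the probability that $i$ independent uniformly random vertices are scattered for this tuple.

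In both $F$ and $U_{n,d}$, the expected number of cycles of length at most $4$ is $O(1)$. Indeed, every cycle uses some number $e\ge1$ of random edges, there are $O(n^e)$ potential short cycles with a given $e$, and each is present with probability $O(n^{-e})$. It is therefore enough to show that $q_b$ is the same, up to a factor $1+o(1)$, for all tuples with at most $\log n$ such cycles.

For such a tuple, all but $O(\log n)$ vertices have exactly $d^2+1$ vertices in their ball of radius $2$. Condition on $v_1,\dots,v_i$ being scattered, where $i<b$. Given the others, each of these vertices is uniform on a set of $n-O(n^{0.6})$ vertices. So with probability $1-O(n^{-0.4})$ its ball has full size and is disjoint from the other balls. The union of the $i$ balls thus has expected size $i(d^2+1)+O(n^{0.2})$. The next vertex must avoid this union and the $O(\log n)$ vertices on double edges. Hence
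\[
\frac{q_{i+1}}{q_i}=1-\frac{i(d^2+1)}n+O(n^{-0.8}),
\qquad\text{and so}\qquad
q_b=\exp\Big(-\frac{d^2+1}n\binom b2+O(n^{-0.2})\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Reveal $B$, the labels of all ordered pairs that meet $B$, and the number of out-neighbours in $V'$ of each $u\in V'$ in $\vec G(p_0)$. This information determines whether the conclusions of Lemma~\ref{lem:prep} hold, and we assume that they do. Fix stars as in \textbf{(c)}, colour them, and define $V_1,\dots,V_d\subseteq V'$ as above.

Given the revealed information, the out-neighbourhoods in $V'$ of the vertices $u\in V'$ are independent uniformly random sets of prescribed sizes, each at least $4dR$. We may generate them as follows. For each $u\in V'$, $r\in[R]$ and $i\in[d]$, independently choose a uniformly random $4$-subset $\Gamma_{r,i}(u)$ of $V'\sm\{u\}$. Then extend the union of the $dR$ sets of $u$, uniformly at random, to a set of the prescribed size. By symmetry this gives the correct distribution.

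As $|V'\sm V_i|=|B|\le n^{0.6}$, the probability that some $\Gamma_{r,i}(u)$ has three elements outside $V_i$ is $O(n\cdot n^{-1.2})=o(1)$. For $u\in V_i$ choose two elements of $\Gamma_{r,i}(u)\cap V_i$ uniformly at random. If there are fewer than two, choose two random elements of $V_i\sm\{u\}$ instead. For each $(r,i)$ we obtain a random $2$-out graph on $V_i$. These $dR$ graphs are independent, and \whp{} they all lie in $G(p_0)$.

In each of these graphs choose a uniformly random perfect matching. If there is none, choose a uniformly random perfect matching of $V_i$. By symmetry, the chosen matchings are independent and uniform on their sets $V_i$. By Theorem~\ref{thm:2out}, \whp{} they all lie in $G(p_0)$.

For each $r\in[R]$, the stars and the $d$ matchings with index $r$ form a multigraph $F_r$. The multigraphs $F_1,\dots,F_R$ are independent copies of $F$, and \whp{} all their edges belong to $G_{\tau_d}$. By Lemma~\ref{lem:hide} and Theorem~\ref{thm:contig}, each of them is simple and has property $\mathcal P$ with probability $e^{-d(d-1)/4}+o(1)$. So the probability that $G_{\tau_d}$ has no spanning $d$-regular subgraph with property $\mathcal P$ is at most
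\[
\big(1-e^{-d(d-1)/4}\big)^R+o(1).
\]
Since $R$ is arbitrary, the theorem follows.
\end{proof}

\section{Extending a given family of matchings}\label{sec:count}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Consider the system with a single type, $[n]$, and with tracks $N_1,\dots,N_k$. Condition (S1) holds because the matchings are disjoint, and (S2) is trivial. In each track, the circuits of size $\ell$ have total weight
\[
\binom{n/2}{\ell}2^{\ell-1}(\ell-1)!\,n^{-\ell}=\frac1{2\ell}+o(1).
\]
If a set of $\ell$ pairs is a circuit of two tracks $i\ne j$, then its $2\ell$ points form a union of cycles of $N_i\cup N_j$. Each of these cycles has at least four points, so such circuits have total weight $O(n^{\ell/2}\cdot n^{-\ell})=o(1)$. Hence $\mu_L=k\sum_{\ell\le L}1/(2\ell)+o(1)$.

By Theorem~\ref{thm:tracks}, the probability we seek is asymptotic to the $k$th power of the corresponding probability for one track. The latter equals $(n-2)!!/(n-1)!!=(1+o(1))\sqrt{\pi/(2n)}$.
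\end{proof}

\end{document}
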